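\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{mainThm}{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[subsubsection]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\Fl}{\mathbb F_\ell}\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\m}{\mathfrak m}\newcommand{\mt}{\widetilde{\mathfrak m}}\newcommand{\n}{\mathfrak n}
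\newcommand{\rb}{\bar\rho}\newcommand{\HH}{\mathcal H}\newcommand{\Ht}{\widetilde H}

\begin{document}
\title{A torsion Jacquet--Langlands correspondence for Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hecke-equivariant Jacquet--Langlands correspondence for the integral first homology of arithmetic hyperbolic $3$-manifolds, of the kind conjectured by Calegari and Venkatesh. It applies to quaternion algebras over an imaginary quadratic field that admit an involution of the second kind, at maximal ideals with large Galois image satisfying some local conditions. The manifolds lie in the boundaries of two Shimura fourfolds. Igusa stacks identify a direct summand of the completed homology of one fourfold with a direct summand for the other, and a Hartogs-type theorem shows that this summand determines the boundary.
\end{abstract}

\maketitle
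\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview} Let $F$ be an imaginary quadratic field and $D$ a quaternion division algebra over $F$. The Jacquet--Langlands correspondence compares the complex homology of the compact hyperbolic $3$-manifolds attached to $D^\times$ with that of the Bianchi manifolds attached to $\GL_2$. It says nothing about torsion classes, which are abundant and usually do not lift to characteristic zero. Calegari and Venkatesh \cite{CV} conjectured that the correspondence holds integrally. Using the Cheeger--M\"uller theorem they compared the orders of the torsion subgroups in many cases, but that method gives no information about Hecke eigenvalues.

For Shimura varieties, integral and mod $\ell$ correspondences come from geometry in characteristic $p$. This goes back to Serre and Ribet and was developed by Helm, Tian--Xiao and Xiao--Zhu, see \cite{Ser}, \cite{Rib}, \cite{Hel}, \cite{TX}, \cite{XZ}. Van Hoften and Sempliner \cite{vHS} recast it in terms of Igusa stacks, and used the spectral action of Fargues--Scholze to transfer mod $\ell$ eigensystems between inner forms.

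Hyperbolic $3$-manifolds are not algebraic varieties. Some of them occur in the boundaries of Shimura varieties for forms of $\mathrm{GU}(2,2)$, but the geometric correspondences that change $D$ live on the basic locus, away from the boundary. We show that they nevertheless determine the homology of the boundary.

\subsection{Main results} Let $S$ be a nonempty finite set of odd primes that split in $F$, and let $D$ be ramified exactly at the places above $S$. Let $U=\prod_{v\notin S}U_v$ be an open subgroup of $\prod_{v\notin S}\GL_2(\OO_F\otimes\Z_v)$. We consider the orbifolds
\[
Y(U)=\GL_2(F)\backslash \mathbf H^3\times\GL_2(\A_{F,f})/U\,U_0(S),\qquad
Y'(U)=D^\times\backslash \mathbf H^3\times (D\otimes\A_f)^\times/U\,\OO_{D,S}^\times .
\]
Here $U_0(S)$ is the product of the Iwahori subgroups at the places above $S$, and $\OO_{D,S}$ is the product of the maximal orders there.

Let $\OO$ be the ring of integers of a finite extension $E/\Q_\ell$, with uniformizer $\varpi$ and residue field $k$. Let $T_0$ be a finite set of primes containing $S$, $\ell$, the primes ramified in $F$ and those where $U_v$ is not maximal. Write $\mathbf T$ for the spherical Hecke algebra of $\GL_{2}$ over $F$ away from $T_0$, with coefficients in $\OO$. A maximal ideal $\m$ is \emph{attached to} a representation $\rb:\Gamma_F\to\GL_2(k)$ of the absolute Galois group if, at the places $\mathfrak v$ away from $T_0$, $\rb$ is unramified and $\rb(\Frob_{\mathfrak v})$ has characteristic polynomial $X^2-T_{\mathfrak v}X+N(\mathfrak v)S_{\mathfrak v}$ modulo $\m$. We write $c$ for complex conjugation.

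\begin{mainThm}\label{Thm:Main}
Let $\ell\ge7$ be a prime that splits in $F$, with $p\not\equiv0,\pm1\bmod\ell$ for all $p\in S$. Let $\m$ be attached to $\rb$, and assume the following.
\begin{itemize}
\item[(a)] The image of $\rb\times\rb^c$ contains a conjugate of $\SL_2(\Fl)\times\SL_2(\Fl)$.
\item[(b)] At each place above $S$, inertia has nontrivial unipotent image under $\rb$.
\end{itemize}
Then for every finitely generated $\OO$-module $V$ with a continuous action of $U_\ell$, there is an isomorphism of $\mathbf T$-modules
\[
H_1(Y'(U),V)_\m\simeq H_1(Y(U),V)_\m .
\]
\end{mainThm}

In particular, $\m$ occurs for $D^\times$ if and only if it occurs for $\GL_2$, and the two localized Hecke algebras are isomorphic. The weight and the level at $\ell$ are arbitrary. We assume neither multiplicity one nor a lift to characteristic zero. There is no ``new'' quotient in the statement because (b) puts us in the situation without oldforms at $S$.

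\begin{Rem}
This is not the whole conjecture of Calegari--Venkatesh. We need $D$ to have an involution of the second kind, and we do not treat ideals at which the level can be lowered at $S$. If $\m$ occurs for $\GL_2$, then $\rb$ exists by Scholze's theorem \cite{Sch1}. For an ideal known only to occur for $D^\times$, the existence of $\rb$ is part of the hypothesis.
\end{Rem}

\subsubsection{} We deduce Theorem \ref{Thm:Main} from a statement about Shimura varieties. Let $X_S$ and $X_\emptyset$ be the Shimura fourfolds of the hyperbolic Hermitian planes over $D$ and over $M_2(F)$. In Section \ref{Sub:Eis} we attach to a twist of $\m$ an Eisenstein maximal ideal $\mt$. We also define an exact functor $J$ that fixes a tame type. Write $\HH_S$ and $\HH_\emptyset$ for the middle-degree cohomology with coefficients in $E/\OO$ at infinite level, localized at $\mt$.

\begin{mainThm}\label{Thm:Shimura}
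Under the hypotheses of Theorem \ref{Thm:Main}, there is an isomorphism $J\HH_S\simeq J\HH_\emptyset$. It is equivariant for $\Gamma_F$, for the group $\GL_4(\Q_\ell)\times\Q_\ell^\times$, and for the Hecke algebra $\mathbf T'$ of Section \ref{Sub:J}.
\end{mainThm}

\subsection{The proofs} The dual $N$ of $J\HH$ is a reflexive module over an Iwasawa algebra $\Lambda$. By Poincar\'e duality, $\Ext^2_\Lambda(N,\Lambda)$ is induced from the completed first homology of the $3$-manifold. This reduces Theorem \ref{Thm:Main} to Theorem \ref{Thm:Shimura}. The use of the boundary to study torsion follows \cite{Sch1}, \cite{NT} and \cite{ACC}.

\subsubsection{} The Galois constituents of $N$ are two characters and one representation of dimension four. Let $e$ be an idempotent that isolates the last of these. Following the method of \cite[Section 8]{vHS}, we compare $eN$ with automorphic forms on a definite unitary group, once at an inert prime and once at a prime in $S$. This shows that $eN$ is the same for both fourfolds. The module $eN$ is projective, so by itself it sees nothing of the boundary.

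\subsubsection{} Over the locus where the four-dimensional Galois representation carried by the Hecke algebra is irreducible, the Galois action recovers $N$ from $eN$. A reflexive module is determined by its behaviour outside codimension two, so it would suffice for the reducible locus to have codimension at least two. We prove this after Taylor--Wiles patching. One codimension is the defect $l_0=1$ of $\GL_2$ over $F$, as in \cite{CG}. The other comes from supercuspidal types at $\ell$, which admit no reducible lifts.

\section{Preliminaries} In Sections \ref{Sub:Groups} and \ref{Sub:Eis} we introduce the groups and the Eisenstein ideal. In Section \ref{Sub:Primes} we choose auxiliary primes, and in Section \ref{Sub:Boundary} we relate the boundary to the middle degree.

The letter $v$ denotes a rational prime. We fix a place of $F$ above each split prime, and call these places $\mathfrak p$ and $\lambda$ for $p\in S$ and $\ell$. The cyclotomic character is $\epsilon$, and $(-)^\vee$ applied to a module is its Pontryagin dual. We enlarge $E$ freely, which is harmless by the Krull--Schmidt theorem.

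\subsection{The groups}\label{Sub:Groups} For $\Sigma\subset S$, let $D_\Sigma$ be the quaternion algebra over $F$ ramified exactly above $\Sigma$. It has a positive involution $*$ of the second kind. Let $G=G_\Sigma$ be the $\Q$-group of similitudes of the hyperbolic Hermitian form on $D_\Sigma^2$. It defines Shimura varieties $X=X_\Sigma$ of PEL type and dimension four, with Hodge cocharacter $\mu$.

The Siegel parabolic $P$ has Levi factor $M=D_\Sigma^\times\times\Gm$, where $(a,\nu)$ acts as $\operatorname{diag}(a,\nu a^{*-1})$. Put
\[
\delta(a,\nu)=N_{F/\Q}(\operatorname{Nrd}a)\,\nu^{-2}.
\]
This character is trivial on the centre of $G$, and the Weyl element $w_0$ normalizing $M$ inverts it. Away from $S$ we identify the triples $(G,P,M)$ for different $\Sigma$. At a split prime $v\notin\Sigma$ we have $G(\Q_v)=\GL_4(\Q_v)\times\Q_v^\times$. At $p\in\Sigma$ we have $G(\Q_p)=\GL_2(D_{\mathfrak p})\times\Q_p^\times$, and we may take $\mu$ to be central in $M$ with $\delta(\mu(z))=z^2$.

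Let $K_\ell\subset G(\Q_\ell)$ be the product of the pro-$\ell$ Iwahori subgroup with $1+\ell\Z_\ell$. It is torsion free because $\ell\ge 7$. Thus $\Lambda=\OO[[K_\ell]]$ is an Auslander regular local domain \cite{Ven}.

\subsection{An Eisenstein ideal}\label{Sub:Eis} Fix a finite set of primes $T\supset T_0$, to be specified in Section \ref{Sec:Proof}, and put $T'=T\setminus\{\ell\}$. For $v\in T'\setminus S$, let $U'_v\subset M(\Z_v)$ be a pro-$v$ principal congruence subgroup whose $\GL_2$-component lies in $U_v$. For $p\in S$, let $U'_p$ be the product of $\Z_p^\times$ with the units of the maximal order if $p\in\Sigma$, and with the Iwahori subgroup otherwise. Each $U_v'$ is stable under $w_0$ and has pro-order prime to $\ell$.

\subsubsection{}\label{Sub:chi} For $v\in T'$ choose $u_v\ne 1$ in $1+2v\Z_v$. We take it congruent to $1$ modulo the level of $U'_v$, and in the kernel of $\det\rb$ at the places above $v$. Let $\chi=\prod_{v\in T'}\chi_v$ be a Dirichlet character, where $\chi_v$ has $v$-power order and conductor. Put
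\[
\chi_M=\chi\circ\delta,\qquad \rb_1=\rb^c\otimes\chi,\qquad \rb_2=\rb_1^{c,\vee}\otimes\epsilon^{-3}.
\]
By taking the orders of the $\chi_v$ large, we arrange that each $\chi_v(u_v)^4$ has order greater than $9$. We also arrange that $\det\rb_1\ne\det\rb_2$ on both decomposition groups at $\ell$.

For $p\in S$ choose an element $\tau_p$ of wild inertia at $\mathfrak p$ such that $\zeta_p=\chi(\tau_p)$ has order greater than $9$. By (b), $\tau_p$ acts on $\rb_1$ and $\rb_2$ by the scalars $\zeta_p$ and $\zeta_p^{-1}$.

\subsubsection{} Consider the eigensystem on $M$ given by $\m$ on $D_\Sigma^\times$ and the trivial character on $\Gm$, and twist it by $\chi_M$. Unnormalized parabolic induction gives a maximal ideal $\n$ of the spherical Hecke algebra of $G$ away from $T$. Let $\mt$ be the dual maximal ideal. Under base change to $\GL_4$ over $F$, the ideal $\mt$ corresponds to $\rb_1\oplus\rb_2$ and $\n$ corresponds to $\rb_1^c\oplus\rb_2^c$, see \cite[Section 2.3]{ACC}.

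The Hecke polynomials that annihilate Frobenius on the homology of $X$ reduce modulo $\mt$ to the characteristic polynomials of
\[
\bar r=\textstyle\bigwedge^2(\rb_1\oplus\rb_2)\otimes\bar\psi=\bigl(\det\rb_1\ \oplus\ \rb_1\otimes\rb_2\ \oplus\ \det\rb_2\bigr)\otimes\bar\psi .
\]
Here $\bar\psi$ is a product of powers of $\epsilon$, $\det\rb$ and $\det\rb^c$. It does not involve $\chi$, because the cocharacter dual to $\delta$ lands in the derived group of $\widehat G$. By (a), the middle summand $\bar r_0$ is absolutely irreducible. The element $\tau_p$ acts on the three summands by $\zeta_p^2$, $1$ and $\zeta_p^{-2}$.

\subsubsection{}\label{Sub:J} For $v\in T'$ and a smooth representation $\pi$ of $G(\Q_v)$ over $\OO$, put
\[
J_v\pi=(\pi_P\otimes\chi_M^{-1})^{U'_v},
\]
where $\pi_P$ is the unnormalized Jacquet module. This functor is exact. Let $J$ be the composite of the $J_v$. It carries an action of the product $\mathbf T'$ of the Hecke algebras of the pairs $(M(\Q_v),U_v')$ for $v\in T'\setminus S$.

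For admissible $\pi$, Jacquet's lemma makes $J_v\pi$ a natural direct summand of $\pi^{K_v}$ for a small pro-$v$ group $K_v$. The dual summand of the contragredient is defined in the same way from the opposite parabolic and $\chi^{-1}$. Conjugating by $w_0$, we see that $J_v$ is its own dual.

\subsection{Auxiliary primes}\label{Sub:Primes} The group $\mathsf H=\SL_2(\Fl)\times\SL_2(\Fl)$ is perfect. It therefore lies in the image of $\rb_1\oplus\rb_2$ over every solvable extension of $F$. For $A\in\GL_2(k)$, the function $h\mapsto\tr(Ah)$ takes at least $\ell$ values on $\SL_2(\Fl)$, since it is affine and nonconstant along some coset of a unipotent subgroup.

\begin{Lem}\label{Lem:q}
There is an odd inert prime $q\notin T$ with $\ell\nmid|G(\mathbb F_q)|$ that has the following property. If $\alpha^{\pm1},\beta^{\pm1}$ are the normalized Frobenius eigenvalues of $\rb_1\oplus\rb_2$ at $q$, with $\alpha,\beta$ belonging to $\rb_1$, then none of $\alpha/\beta,\ \alpha\beta,\ \alpha^2,\ \beta^2$ lies in $\{1,q^{2},q^{-2}\}$.
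\end{Lem}
\begin{proof}
Choose $\sigma\in\Gamma_\Q\setminus\Gamma_F$ with $\epsilon(\sigma)^4\ne1$ and $\epsilon(\sigma)^3\neq-1$ in $\Fl$. This gives the condition on $|G(\mathbb F_q)|$. Multiplying $\sigma$ by elements that map to $\SL_2(\Fl)\times1$, we obtain at least $7$ values of $\tr\rb_1(\sigma^2)$ with the same determinant. At most four of them violate the condition on $\alpha/\beta$. Multiplying $\sigma$ by $\tau_p^j$ then multiplies $\alpha$ and $\beta$ by $\zeta_p^{2j}$, and the remaining conditions exclude at most nine values of $\zeta_p^{4j}$. Now apply the Chebotarev density theorem.
\end{proof}

\begin{Lem}\label{Lem:TW}
There is an $n\ge1$ such that for each $m\ge 1$ there is a set $Q_m$ of $n$ split primes outside $T$ with the following properties. Each $v\in Q_m$ is congruent to $1$ modulo $\ell^m$, and $(\rb_1\oplus\rb_2)(\Frob_v)$ has four distinct eigenvalues. No nonzero class in $H^1(\Gamma_{F,T},\ad\rb_1(1))$ is locally trivial at $Q_m$.
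\end{Lem}
\begin{proof}
Let $L$ be the field cut out by $\rb$, $\rb^c$, $\chi$ and $\mu_{\ell^m}$. By the theorems of Dickson and Goursat, $\operatorname{Gal}(L/F)$ is an extension of an abelian group by $\SL_2(k')^2$ for a finite field $k'$. Since $\ell\ge7$ and $\epsilon\ne1$, it follows that $H^1(L/F,\ad\rb_1(1))=0$. So the values of a nonzero class $\phi$ on $\Gamma_L$ span a submodule containing the scalars or the trace zero matrices. Fix $h\in\mathsf H$ with four distinct eigenvalues. Neither of these two submodules lies in $(h-1)\ad\rb_1$, so $h$ has a lift $\sigma\in\Gamma_F$ with $\phi(\sigma)\notin(h-1)\ad\rb_1$. By Chebotarev, $\phi$ is locally nontrivial at a suitable prime. We may therefore take any $n\geq 1$ that is at least $\dim H^1(\Gamma_{F,T},\ad\rb_1(1))$.
\end{proof}

\subsection{The boundary}\label{Sub:Boundary} From now on $T^+$ is either $T$ or $T\cup Q_m$, and all levels are neat and hyperspecial outside $T^+$. We write $\Ht^i$ for the colimit of cohomology with coefficients in $E/\OO$ over all levels at $T^+$, and put $\HH_\Sigma=\Ht^4(X_\Sigma)_{\mt}$. For a fixed tame level $K^\ell$, we write $\Ht_i$ for completed homology with coefficients in $\OO$, with the transposed Hecke action. Let $\partial X$ be the Borel--Serre boundary, and $Y_M$ the locally symmetric space of $M$.

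\begin{Lem}\label{Lem:Boundary}
We have $\Ht^i(\partial X)_\n=\Ind_P^G\Ht^i(Y_M)_\n$, and this vanishes for $i\ne1,2$. Moreover $\Ht^1(Y_M)_\n=\sigma_1\oplus\sigma_2$, where the centre of $D_\Sigma^\times$ acts on $\sigma_j$ with residual character $\epsilon^{-1}\det\rb_j^c$. The same vanishing holds for $\mt$.
\end{Lem}
\begin{proof}
No character $\eta$ of $\Gamma_F$ has $\eta(g)$ an eigenvalue of $(\rb_1\oplus\rb_2)(g)$ for all $g$, as one sees by restricting to $\mathsf H$. An eigensystem above $\n$ on a stratum other than the Siegel stratum would produce such an $\eta$ from its central character. An eigensystem in $H^0(Y_M)$ would also produce one. The nilmanifolds in the Siegel stratum are acyclic at infinite level, and $\Ht^3(Y_M)=0$. This proves the first assertion, compare \cite[Section 2.4]{ACC}.

The central character of an eigensystem on $Y_M$ above $\n$, multiplied by $\epsilon$, is a character $\omega$ such that $\omega(g)$ is an eigenvalue of $\bigwedge^2(\rb_1^c\oplus\rb^c_2)(g)$ for all $g$. After multiplying $g$ by a suitable element of the commutator subgroup, $\omega(g)$ is not an eigenvalue of $(\rb_1^c\otimes\rb_2^c)(g)$. Hence $\omega(g)\in\{\det\rb^c_1(g),\det\rb^c_2(g)\}$ for all $g$. A group is not the union of two proper subgroups, so $\omega$ is one of the two determinants.
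\end{proof}

\begin{Prop}\label{Prop:Reflexive}
Put $\widetilde N=\Ht_4(X)_{\mt}=(\HH_\Sigma^{K^\ell})^\vee$. Then $\Ht_i(X)_{\mt}=0$ for $i\ne4$, and $\widetilde N$ is the kernel of a map between finite free $\Lambda$-modules. Moreover
\[
\Ext^2_\Lambda(\widetilde N,\Lambda)\simeq\Ht_1(\partial X)_\n ,
\]
compatibly with $G(\Q_\ell)$ and with transposition of Hecke operators.
\end{Prop}
\begin{proof}
Yang and Zhu \cite{YZ}, extending work of Caraiani--Scholze and Koshikawa, prove the following for Shimura varieties of abelian type when $\ell$ exceeds the Coxeter number. After localization at a Satake parameter that is generic at an odd unramified prime $v$, mod $\ell$ cohomology vanishes below the middle degree, and compactly supported cohomology vanishes above it. For $\GL_4$, generic means that no ratio of two of the eigenvalues equals $v$. Primes as in Lemma \ref{Lem:TW} show that this applies to $\mt$ and to $\n$.

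Thus $\Ht_i(X)_{\mt}=0$ for $i<4$, and completed Borel--Moore homology is computed by a complex of finite free $\Lambda$-modules in degrees at most $4$. The boundary has no completed homology in degrees at least $3$, by Lemma \ref{Lem:Boundary}. Hence $\Ht_i(X)_{\mt}=\Ht_i^{\rm BM}(X)_{\mt}$ for $i\ge4$, which proves the first two assertions. The duality spectral sequence $\Ext^i_\Lambda(\Ht_j,\Lambda)\Rightarrow\Ht^{\rm BM}_{8-i-j}$ of \cite{CE} degenerates, and gives $\Ext^2_\Lambda(\widetilde N,\Lambda)=\Ht_2^{\rm BM}(X)_\n=\Ht_1(\partial X)_\n$.
\end{proof}

\section{The Galois action} In Section \ref{Sub:Classical} we study a dense set of classical points. In Section \ref{Sub:Red} we deduce that $\widetilde N$ is generated by its $\bar r_0$-part away from the reducible locus.

\subsection{Classical points}\label{Sub:Classical} Fix an affine generic character $\vartheta$ of $K_\ell$. The irreducible smooth representations containing $\vartheta$ are simple supercuspidal, and they lie in finitely many inertial classes. Let $\Xi$ be the set of algebraic representations of $\GL_4\times\Gm$ whose highest weight satisfies $a_1>a_2>a_3>a_4$ and $a_1+a_4>a_2+a_3$. Let $\mathcal W$ consist of one $K_\ell$-stable lattice in $\vartheta\otimes\xi$ for each $\xi\in\Xi$. The next lemma is a variant of the capture results of Emerton--Pa\v sk\=unas \cite{EP}.

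\begin{Lem}\label{Lem:Capture}
Every nonzero element of $\Lambda$ acts nontrivially on some $W\in\mathcal W$. Hence $\widetilde N$ embeds in $\prod_W\Hom_\OO(W,\widetilde N\otimes_\Lambda W[1/\ell])$.
\end{Lem}
\begin{proof}
Let $f$ be the highest weight matrix coefficient of a member of $\Xi$. It takes values in $1+\ell\Z_\ell$ on $K_\ell$. The set $\Xi$ is an open cone, so for any polynomial function $g$ and $j\gg0$, the function $\vartheta f^jg$ is a sum of matrix coefficients of members of $\mathcal W$. Taking $j=\ell^m$ with $m\to\infty$ shows that these coefficients span a dense subspace of $C(K_\ell,E)$. The second assertion follows because $\widetilde N$ embeds in a free module.
\end{proof}

For $W\in\mathcal W$, let $H_\Sigma(W)$ be the admissible representation of $G_\Sigma(\A_f^\ell)$ given by the middle homology of $X_\Sigma$ at level $K_\ell$, with coefficients in $W\otimes\overline\Q_\ell$. Its $\mt$-part at level $K^\ell$ is $\widetilde N\otimes_\Lambda W\otimes\overline\Q_\ell$.

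\begin{Prop}\label{Prop:Classical}
Let $\pi$ be a constituent of $H_\Sigma(W)$ that contributes at $\mt$.
\begin{enumerate}
\item There is a representation $\rho_\pi:\Gamma_F\to\GL_4(\overline\Q_\ell)$ with $\rho_\pi^c\simeq\rho_\pi^\vee\epsilon^{-3}$ that lifts $\rb_1\oplus\rb_2$ and matches $\pi$ at all split primes outside $\Sigma$. At $\lambda$ it is potentially crystalline, with weights determined by $W$ and with a simple supercuspidal inertial type.
\item The Galois representation on the $\pi$-isotypic part is a direct sum of copies of an irreducible representation $r_\pi=\bigwedge^2\rho_\pi\otimes\psi_\pi$ that lifts $\bar r$.
\item For $p\in S\setminus\Sigma$, the reduction of $\pi_p$ is an irreducible representation $\bar\pi_p$ that is independent of $\pi$, and $\dim J_p\bar\pi_p=1$.
\item For $p\in\Sigma$, the spaces $J_pH_\Sigma(W)_{\mt}$ and $J_pH_{\Sigma\setminus p}(W)_{\mt}$ have the same dimension at every level away from $p$.
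\end{enumerate}
\end{Prop}
\begin{proof}
We begin with a comparison of simple trace formulas, in the manner of \cite{Kot2} and \cite{HL}. The homology with coefficients in $W$ is cuspidal because of $\vartheta$, and it lies in degree four because the weight is regular. Arthur's formula \cite[Theorem 6.1]{Art} computes the trace of a Hecke operator on it. The idempotent of $\vartheta$ has vanishing constant terms, so only semisimple classes $\gamma$ that are elliptic at $\ell$ contribute. For these, $Z(\widehat{G}_\gamma)^{\Gamma_{\Q_\ell}}=Z(\widehat G)$, so Kottwitz's group $\mathfrak K(G_\gamma/\Q)$ is trivial. By \cite[Section 9.6]{Kot1} the geometric side is therefore stable. The groups $G_\Sigma$ and $G_\emptyset$ agree outside $\Sigma$ and have Kottwitz sign $1$ at $\Sigma$. So in the Grothendieck group, $H_\Sigma(W)$ is obtained from $H_\emptyset(W)$ by applying the local Jacquet--Langlands map of \cite{DKV} at the primes in $\Sigma$.

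Thus $\pi$ agrees outside $\Sigma$ with a constituent of $H_\emptyset(W)$. That constituent has a base change to $\GL_4\times\GL_1$ over $F$, compatible at split and at unramified primes \cite{Shi}. The base change is supercuspidal at $\lambda$, hence cuspidal. Now (1) follows from \cite{CH} and \cite{Car}.

Let $p\in S$. The element $\tau_p$ splits $\rho_\pi|_{\mathfrak p}$ into lifts of $\rb_1$ and $\rb_2$. By (b) and the condition $p^2\not\equiv1\bmod\ell$, both lifts have nonzero monodromy. So on $\GL_4(\Q_p)$ the local component is $\mathrm{St}_2(\xi_1)\times\mathrm{St}_2(\xi_2)$. The reductions of the $\xi_i$ and of the similitude character are determined by $\mt$, and $\xi_1/\xi_2$ is wildly ramified. The reduction of this representation is irreducible \cite{Vig}, and $J_p$ of it is a line. Its transfer to $\GL_2(D_{\mathfrak p})$ is $\xi_1\circ\operatorname{Nrd}\times\xi_2\circ\operatorname{Nrd}$, and $J_p$ of this is also a line. This proves (3) and (4).

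For (2), note that $\rho_\pi$ is irreducible, already at $\lambda$. It is not induced. Indeed, an inducing field has solvable Galois closure, and over that field $\rb_1$ and $\rb_2$ remain irreducible and are not Galois conjugate. An irreducible representation with distinct Hodge--Tate weights is induced from a strongly irreducible one, so $\rho_\pi$ is strongly irreducible. The proper connected irreducible subgroups of $\SL_4$ preserve a bilinear form, and this would force $a_1+a_4=a_2+a_3$. So the Zariski closure $\mathsf G$ of the image of $r_\pi$ is the product of $\mathrm{SO}_6$ with a group of scalars.

Let $R$ be the Galois representation on the $\pi$-isotypic part. The Eichler--Shimura relation at split primes (\cite{Wed}, \cite{DvHKZ}, \cite{DvHKZ2}) and Chebotarev show that the characteristic polynomial of $r_\pi(g)$ annihilates $R(g)$ for all $g$. We argue as in \cite{BLR} and \cite{Nek}. The relation persists on the Zariski closure of the image of $r_\pi\oplus R$. So this group is $\mathsf G\ltimes\mathsf U$ with $\mathsf U$ unipotent, and the weights of $\mathsf G$ on $R$ are weights of $r_\pi$. Hence $R\simeq r_\pi^{\oplus j}$ as a representation of $\mathsf G$. Every constituent of $\End(r_\pi)$ has a zero weight. If $\mathsf U\ne1$, then some $u\ne1$ in $\mathsf U$ commutes with an element $t\in\mathsf G$ that has six distinct eigenvalues. The element $tu$ is annihilated by a separable polynomial and is not semisimple, a contradiction.
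\end{proof}

\subsection{The reducibility ideal}\label{Sub:Red} By Lemma \ref{Lem:Capture} and Proposition \ref{Prop:Classical}, every Galois constituent of $\widetilde N$ is a constituent of $\bar r$. Choose an idempotent $e\in\OO[[\Gamma_F]]$ such that $\OO[[\Gamma_F]]e$ is a projective cover of $\bar r_0$. For a discrete Galois module $H$, put $H_0=(eH^\vee)^\vee$.

\subsubsection{}\label{Sub:Idem} Suppose that an idempotent $e'$ has rank $j$ on $\bar r_0$ and kills the two characters in $\bar r$. Decomposing $\OO[[\Gamma_F]]e'$ into projective covers gives a natural isomorphism $e'\widetilde N\simeq(e\widetilde N)^{\oplus j}$. For example, the $\tau_p$-invariants of $\HH_\Sigma$ are isomorphic to $\HH_{\Sigma,0}^{\oplus4}$.

\subsubsection{} Fix tame levels for $G_S$ and $G_\emptyset$. Let $\T$ be the closed subalgebra of $\End_\Lambda(\widetilde N_S\oplus\widetilde N_\emptyset)$ generated by the spherical operators at split primes outside $T^+$. It is a reduced complete local Noetherian ring, carrying a pseudocharacter and a character $\psi$ that interpolate the $\rho_\pi$ and the $\psi_\pi$. By \cite[Theorem 1.4.4]{BC}, the pseudocharacter is the trace of a representation
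\[
\rho(g)=\begin{pmatrix}a(g)&b(g)\\c(g)&d(g)\end{pmatrix}\in\begin{pmatrix}M_2(\T)&M_2(B)\\M_2(C)&M_2(\T)\end{pmatrix}.
\]
Here $B$ and $C$ are the fractional ideals generated by the entries of $b$ and $c$. We fix $p\in S$ and choose the basis so that $\rho(\tau_p)=\operatorname{diag}(\zeta_p,\zeta_p,\zeta_p^{-1},\zeta_p^{-1})$. The \emph{reducibility ideal} is $I=BC\subset\T$. Let $\mathcal E$ be the image of $\T[\Gamma_F]$ in $\End_\Lambda(\widetilde N_S\oplus\widetilde N_\emptyset)$.

\begin{Lem}\label{Lem:Morita}
We have $e\mathcal Ee=\T e$ and $I\subset\mathcal Ee\mathcal E$. If $x\in\widetilde N$ satisfies $eyx=0$ for all $y\in\Gamma_F$, then $x=0$.
\end{Lem}
\begin{proof}
The idempotent $e$ has rank one on each of the irreducible representations $r_\pi$. The first and last assertions follow from this and Lemma \ref{Lem:Capture}. For the same reason, $\mathcal E$ is a quotient of the algebra generated by $r=\bigwedge^2\rho\otimes\psi$.

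Let $e_+,e_0,e_-$ be the projectors onto the eigenspaces of $r(\tau_p)$ for $\zeta_p^2,1,\zeta_p^{-2}$. Then $e_0\in\mathcal Ee\mathcal E$, because $e_0$ kills the simple modules of $\mathcal E/\mathcal Ee\mathcal E$. Expanding the determinant of $a(g)a(h)+b(g)c(h)$ gives
\[
e_+r(g)e_0r(h)e_+=\text{unit}\cdot\tr\bigl(a(g)^{-1}b(g)\,c(h)a(h)^{-1}\bigr)\,e_+ .
\]
We claim that the matrices $a(g)^{-1}b(g)$ span $M_2(B)$. On the kernel of $\rb_1\oplus\rb_2$, the reduction $\bar b$ is an equivariant homomorphism to $\Hom(\rb_2,\rb_1)\otimes(B\otimes_\T k)$. By absolute irreducibility, its image spans $\Hom(\rb_2,\rb_1)\otimes B'$ for some subspace $B'$. Modulo $B'$, the cocycle $\bar b$ factors through the image of $\rb_1\oplus\rb_2$, in which $\tau_p$ is central. Then $\bar b(g\tau_p)=\bar b(\tau_pg)$ forces $\bar b=0$ modulo $B'$. So $B'=B\otimes_\T k$, and the claim follows from Nakayama's lemma.

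The same argument applies to $C$, so $Ie_+\subset\mathcal Ee_0\mathcal E$. By symmetry this also holds for $e_-$.
\end{proof}

\section{Comparison with definite unitary groups} In this section we show that $J\HH_{\Sigma,0}$ does not depend on $\Sigma$. We recall Igusa sheaves in Section \ref{Sub:Igusa}. We apply them at the inert prime $q$ in Section \ref{Sub:Inert}, and at the primes of $S$ in Section \ref{Sub:Split}.

\subsection{Recollections on Igusa sheaves}\label{Sub:Igusa} Let $v\ne\ell$ be an odd prime unramified in $F$, let $K^v$ be a neat level, and let $A=\varpi^{-j}\OO/\OO$. Push the constant sheaf $A$ forward from the Igusa stack to $\operatorname{Bun}_{G,-\mu}$, and extend by zero. The result is a sheaf $\mathcal F$ on $\operatorname{Bun}_G$ with a $G(\Q_v)\times W_{F_v}$-equivariant isomorphism
\begin{equation}\label{Eq:Igusa}
i_1^*T_\mu\mathcal F\simeq R\Gamma(X_{K^v},A)[4](2),
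\end{equation}
see \cite[Section 8.4]{DvHKZ} and \cite[Section 8.2]{vHS}. Here $W_{F_v}$ is the Weil group at the chosen place.

Let $b$ be the basic point of $\operatorname{Bun}_{G,-\mu}$. Let $G'$ be the inner form of $G$ that is compact modulo centre at infinity, equals $G_b$ at $v$, and equals $G$ at the other places. By basic uniformization (\cite[Theorem 6.30]{RZ}, \cite[Section 6.4]{vHS}), the stalk $i_b^*\mathcal F$ is the space of locally constant $A$-valued functions on $G'(\Q)\backslash G'(\A_f)/K^v$. All of this is compatible with Hecke operators away from $v$ and with changing $K^v$ and $j$.

\subsubsection{} Let $G_\Sigma^{\rm def}$ be the definite inner form of $G_\Sigma$ that agrees with it at all finite places. It is unique by the Hasse principle for adjoint groups. Its centre is an induced torus, so the identification of the finite adelic points is unique up to conjugation. Let $\mathcal A_\Sigma$ be the $\mt$-part of the space of locally constant $E/\OO$-valued functions on $G^{\rm def}_\Sigma(\Q)\backslash G^{\rm def}_\Sigma(\A_f)$ that are unramified outside $T^+$.

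\subsection{An inert prime}\label{Sub:Inert} The following argument is an integral form of the one in \cite[Section 8.4]{vHS}. The corresponding cycles on the basic locus are those of \cite{XZ}.

\begin{Prop}\label{Prop:Inert}
There is an isomorphism $\HH_{\Sigma,0}^{\oplus2}\simeq\mathcal A_\Sigma^{\oplus2}$, equivariant for $G_\Sigma(\Q_{T^+})$ and for the Hecke operators away from $q$. In particular, $e\widetilde N$ is free over $\Lambda$.
\end{Prop}
\begin{proof}
Take $v=q$. Let $\mu_0$ be the central cocharacter $z\mapsto(1,z)$ of $G_F=\GL_4\times\Gm$. The weights of $V_\mu\otimes V_{\mu_0}^{-1}$ are the $\varepsilon_i+\varepsilon_j$ with $i<j$, and Frobenius $\sigma$ acts by $\varepsilon_i\mapsto-\varepsilon_{5-i}$. Exactly two of these weights, $\varepsilon_1+\varepsilon_4$ and $\varepsilon_2+\varepsilon_3$, are trivial on the fixed subgroup $\widehat T^\sigma$ of the dual torus. In particular, $\mu$ and $\mu_0$ have the same Kottwitz invariant. So $G'=G_\Sigma^{\rm def}$, and $T_{\mu_0}$ is a translation with $i_1^*T_{\mu_0}\mathcal F=i_b^*\mathcal F$.

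Let $\phi$ be the Satake parameter of $\mt$ at $q$. By Lemma \ref{Lem:q} it has centralizer $\widehat T^\sigma$, and Frobenius has no eigenvalue $q^{\pm1}$ on the Lie algebra of $\widehat G$. Hence all parameters near $\phi$ are unramified and regular semisimple. Over the completed local ring of the coarse moduli space at $\phi$, the stack of parameters is therefore a gerbe banded by $\widehat T^\sigma$.

On this gerbe, consider the action of the Frobenius element of $W_{F_q}$ on the bundle $\mathcal V_\mu\otimes\mathcal V_{\mu_0}^{-1}$. It is trivial on the two weights above. Its other eigenvalues reduce to $(\alpha\beta)^{\pm1}$ and $(\alpha/\beta)^{\pm1}$, which differ from $1$. The Frobenius invariants thus form a direct summand of rank two on which $\widehat T^\sigma$ acts trivially, and so they form a trivial bundle. By flat base change there are maps
\[
\mathcal V_{\mu_0}^{\oplus2}\to\mathcal V_\mu\to\mathcal V_{\mu_0}^{\oplus2}
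\]
on the stack of parameters which, after localization at $\phi$, identify $\mathcal V_{\mu_0}^{\oplus2}$ with the generalized eigenspace of Frobenius for its double eigenvalue.

The spectral action \cite[Theorem X.0.1]{FS} turns these maps into natural transformations between $T_{\mu_0}^{\oplus 2}$ and $T_\mu$, compatibly with the Weil group. Apply them to $\mathcal F$ and use \eqref{Eq:Igusa}. Then take invariants under the hyperspecial subgroup at $q$, which is exact, and localize at $\mt$. We find that $\mathcal A_\Sigma^{\oplus2}$ is the corresponding generalized eigenspace in $\HH_\Sigma$. The double eigenvalue occurs twice on $\bar r_0$ and not on the two characters, so Section \ref{Sub:Idem} applies. The final assertion holds because the level is neat.
\end{proof}

\subsection{A prime dividing the discriminant}\label{Sub:Split}

\begin{Prop}\label{Prop:Split}
Let $p\in\Sigma$. There is an isomorphism $(J_p\HH_{\Sigma,0})^{\oplus4}\simeq(J_p\mathcal A_{\Sigma\setminus p})^{\oplus4}$, equivariant for the group actions and the Hecke operators away from $p$.
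\end{Prop}
\begin{proof}
Take $v=p$. The stack $\operatorname{Bun}_{G,-\mu}$ has two points. The basic point $b$ has $G_b=\GL_4\times\Gm$, so that $G'=G^{\rm def}_{\Sigma\setminus p}$. The ordinary point $o$ has $G_o=M$. For a sheaf $\mathcal G$ on $\operatorname{Bun}_G$, put
\[
\Phi^i(\mathcal G)=J_p\,H^i(i_1^*T_\mu\mathcal G)^{\tau_p=1}.
\]
The element $\tau_p$ generates a pro-$p$ group, so $\Phi^\bullet$ is a cohomological functor.

\smallskip
\emph{Step 1: the ordinary point does not contribute.} Let $\sigma$ be a smooth representation of $M(\Q_p)$. Then $i_1^*T_\mu i_{o!}\sigma$ is a shift of the parabolic induction of an unramified twist of $\sigma$. Inertia acts on it through the Artin map and a central cocharacter of $M$ conjugate to $\mu^{\pm1}$. This is the simplest case of the Harris--Viehmann formula, see \cite[Section 4.2]{HI}.

So on $\tau_p$-invariants we may assume that $z$ acts trivially on $\sigma$, where $z\in U'_p$ is a central element of $M(\Q_p)$ with $\chi_M(z)=\zeta_p^{\pm2}$. The Jacquet module of the induced representation has two graded pieces. The element $z$ acts trivially on one of them, and $w_0zw_0^{-1}$ acts trivially on the other. Since $\chi_M$ is nontrivial on both elements, $J_p$ kills both pieces. By excision,
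\begin{equation}\label{Eq:Basic}
\Phi^i(i_{b!}\mathcal A_{\Sigma\setminus p}^{K^p}[\varpi^j])\simeq J_pH^{4+i}(X_{\Sigma,K^p},\varpi^{-j}\OO/\OO)_{\mt}^{\tau_p=1}.
\end{equation}
By Propositions \ref{Prop:Reflexive} and \ref{Prop:Inert}, the right side vanishes for $i\ne0$.

\smallskip
\emph{Step 2: exactness.} We may assume that $\mathcal A_{\Sigma\setminus p}\ne0$. All its irreducible $G_b(\Q_p)$-subquotients are isomorphic to a single representation $\bar\pi$ with $\dim J_p\bar\pi=1$. Indeed, $K_\ell$ is a pro-$\ell$ group, so it suffices to check this on the $K_\ell$-invariant $\varpi$-torsion. By Proposition \ref{Prop:Inert} this is dual to a quotient of the lattice $e\widetilde N_{\Sigma\setminus p}\otimes_\Lambda W$, and Proposition \ref{Prop:Classical}(3) applies.

Let $\mathcal C$ be the category of smooth representations of finite length whose constituents are all isomorphic to $\bar\pi$. It contains the admissible representations $\mathcal A_{\Sigma\setminus p}^{K^p}[\varpi^j]$. The functors $\Phi^i i_{b!}$ take finite values on $\mathcal C$ and vanish for $|i|\gg0$, since Hecke operators preserve admissibility \cite[Theorem IX.0.1]{FS}. Let $i$ be maximal with $\Phi^i(i_{b!}\bar\pi)\ne0$, if there is such an $i$. Then $\Phi^ii_{b!}$ is right exact, and so it is nonzero on every nonzero object of $\mathcal C$. Step 1 forces $i=0$. The same argument applies to the minimal $i$. Hence $\Phi^0i_{b!}$ is exact on $\mathcal C$.

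\smallskip
\emph{Step 3: the multiplicity.} The dual of an exact $\OO$-linear functor from $\mathcal C$ to finite $\OO$-modules is represented by an injective ind-object. This object is a finite sum of injective envelopes of $\bar\pi$. Therefore $\Phi^0i_{b!}\simeq J_p^{\oplus r}$ for some $r\geq 0$, and \eqref{Eq:Basic} gives $(J_p\HH_{\Sigma,0})^{\oplus4}\simeq(J_p\mathcal A_{\Sigma\setminus p})^{\oplus r}$.

Choose a tame level and a $W$ with $J_pH_{\Sigma\setminus p}(W)_{\mt}\ne0$. The idempotent $e$ cuts out one sixth of the dimension of each classical space. Propositions \ref{Prop:Classical}(4) and \ref{Prop:Inert} now give $r=4$.
\end{proof}

Applying the two propositions alternately, one prime of $S$ at a time, we obtain the following.

\begin{Cor}\label{Cor:Middle}
There is an isomorphism $(J\HH_{S,0})^{\oplus4}\simeq(J\HH_{\emptyset,0})^{\oplus4}$. It is equivariant for $G(\Q_\ell)$, for $\mathbf T'$, for the groups $G(\Q_v)$ with $v\in T^+\setminus T$, and for the spherical operators at split primes.
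\end{Cor}

\section{Extension across the reducible locus} In Section \ref{Sub:Patch} we patch. In Section \ref{Sub:Codim} we show that the reducible locus has codimension at least two in the limit, and in Section \ref{Sub:Hartogs} we prove Theorem \ref{Thm:Shimura}. Throughout, $\Sigma$ is $S$ or $\emptyset$, and we often omit it from the notation.

\subsection{Patching}\label{Sub:Patch} Put $N=(J\HH_\Sigma)^\vee$, with $T^+=T$. For $v\in Q_m$, the Iwahori subgroup of $\GL_4(\Q_v)$ surjects onto $(\Z/\ell^m)^4$. Let $\Delta_m\simeq(\Z/\ell^m)^{4n}$ be the product of these quotients. Define $N_m$ as we defined $N$, at the level given by the kernels of these surjections, and localize at an ordering of the Frobenius eigenvalues at each $v\in Q_m$. The usual Taylor--Wiles argument \cite[Section 6.5]{ACC} and Proposition \ref{Prop:Reflexive} give
\[
N_m\otimes^{\mathbb L}_{\OO[\Delta_m]}\OO\simeq N,
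\]
equivariantly for $\Gamma_F$, $G(\Q_\ell)$ and $\mathbf T'$. The same holds for the complexes computing Borel--Moore homology. We write $\T_m$ and $I_m$ for the Hecke algebra and the reducibility ideal at this level.

Finitely generated $\Lambda$-modules equipped with continuous operators satisfy the Krull--Schmidt theorem, so we can cancel the multiplicity in Corollary \ref{Cor:Middle}. This gives isomorphisms
\[
\varphi_m:eN_{S,m}\xrightarrow{\ \sim\ }eN_{\emptyset,m}
\]
that commute with $G(\Q_\ell)$, $\mathbf T'$, $\T_m$ and $\Delta_m$. No compatibility between different $m$ is needed.

\subsubsection{} We use ultrapatching, as in \cite[Section 9]{Sch2} and \cite{GN}. Write $\OO[\Delta_m]$ as a quotient of $\OO[[s_1,\dots,s_{4n}]]$. Put $\Lambda_\infty=\Lambda[[s_1,\dots,s_{4n}]]$ and $\mathfrak a=(s_1,\dots,s_{4n})$. Fix a nonprincipal ultrafilter and define
\[
N_\infty=\varprojlim_{\mathfrak b}\ \operatorname*{ulim}_m\ N_m/\mathfrak bN_m,
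\]
where $\mathfrak b$ runs over the open ideals of $\Lambda_\infty$. Any sequence of $\Lambda[\Delta_m]$-linear maps patches, compatibly with composition. Thus $\OO[[\Gamma_F]]$ and $I_\infty=\prod_mI_m$ act on $N_\infty$, and the $\varphi_m$ give an isomorphism $\varphi:eN_{S,\infty}\to eN_{\emptyset,\infty}$.

\begin{Lem}\label{Lem:Patched}
The sequence $s_1,\dots,s_{4n}$ is regular on $N_\infty$, with quotient $N$. The module $N_\infty$ is the kernel of a map between finite free $\Lambda_\infty$-modules. There are $y_1,\dots,y_s\in\Gamma_F$ such that $x\mapsto(ey_jx)_j$ is injective on both $N$ and $N_\infty$.
\end{Lem}
\begin{proof}
The minimal complexes computing homology and Borel--Moore homology have ranks independent of $m$. They patch, together with the map between them. By Nakayama's lemma, a complex of finite free $\Lambda_\infty$-modules is exact in every degree in which it is exact modulo $\mathfrak a$. So the first patched complex is a resolution of $N_\infty$. Applying the same remark to the cone identifies $N_\infty$ with the top homology of the second. This proves the first two assertions.

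By Lemma \ref{Lem:Morita}, the maps $ey$ are jointly injective on $N$. Their kernels are saturated submodules, so finitely many of them suffice. Injectivity lifts to $N_\infty$ because $\mathfrak a$ is regular on the target.
\end{proof}

\subsection{The reducible locus}\label{Sub:Codim}

\begin{Lem}\label{Lem:Bounds}
Put $Z_m=eN_m/I_meN_m$.
\begin{enumerate}
\item For each $W\in\mathcal W$, a power of $\varpi$ independent of $m$ kills $Z_m\otimes_\Lambda W$.
\item There is a constant $\kappa$ such that $(Z_m\otimes_\Lambda k)/\mathfrak a^t$ has length at most $\kappa t^{4n-1}$ for all $m,t\ge1$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix $W$. Let $R_W$ be the reduced $\OO$-flat framed potentially crystalline deformation ring of $(\rb_1\oplus\rb_2)|_\lambda$, for the weights and the finitely many types in Proposition \ref{Prop:Classical}(1). Let $R_W^{\rm spl}$ be its quotient on which the off-diagonal blocks vanish. Representations of these types are irreducible, so a power of $\varpi$ is zero in $R^{\rm spl}_W$.

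\smallskip
\emph{Step 1: we have $\dim R_W^{\rm spl}\le10$.} We use the Emerton--Gee stacks $\mathcal X_d$ for $\Q_\ell$. The reduced stack of $\mathcal X_d$ has dimension $d(d-1)/2$, and the diagonal of $\mathcal X_d$ is affine and of finite presentation. The ring $R_W/\varpi$ is versal for a closed substack $\mathcal Y\subset\mathcal X_4$ that is algebraic and of finite type over $k$. For these facts see \cite[Theorem 1.2.1 and Sections 3.2, 4.8]{EG}.

A direct sum decomposition is the same as an involution, so the map $\mathcal X_2\times\mathcal X_2\to\mathcal X_4$ is representable and of finite type. The preimage of $\mathcal Y$ is thus an algebraic stack of finite type that is closed in $\mathcal X_2\times\mathcal X_2$. It has dimension at most $2$. The ring $R_W^{\rm spl}/\varpi$ is its framed versal ring, and the framing adds $\dim(\GL_2\times\GL_2)=8$, exactly as in the proof of \cite[Theorem 4.8.14]{EG}.

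\smallskip
\emph{Step 2: proof of (1).} The module $eN_m\otimes_\Lambda W$ is $\OO$-flat by Proposition \ref{Prop:Inert}. So the image $\T_W$ of $\T_m$ in its endomorphisms is reduced and finite flat over $\OO$, and all its points are classical. Form $\rho$, $B$, $C$ and $I$ for $\T_W$ as in Section \ref{Sub:Red}, and put
\[
\mathsf A=\T_W[Bz,Cz^{-1}]\subset\T_W[1/\ell][z^{\pm1}].
\]
Conjugating $\rho$ by $\operatorname{diag}(z,z,1,1)$ gives a representation over $\mathsf A$. It reduces to $\rb_1\oplus\rb_2$ at the maximal ideal containing $Bz$ and $Cz^{-1}$. The completion of $\mathsf A$ at that ideal is reduced and $\OO$-flat, and its $\overline\Q_\ell$-points give conjugates of the $\rho_\pi$. So the completion is an $R_W$-algebra. Consequently $\T_W/I=\mathsf A/(Bz,Cz^{-1})$ is an $R^{\rm spl}_W$-algebra. This proves (1).

\smallskip
\emph{Step 3: proof of (2).} Over $\T_W/I$ we have $\rho=\rho_1\oplus\rho_2$. Here $\rho_1$ is a deformation of $\rb_1$ unramified outside $T\cup Q_m$, and $\rho_2\simeq\rho_1^{c,\vee}\epsilon^{-3}$ by uniqueness of the decomposition. Let $R_m\subset\T_W/(I,\varpi)$ be the image of the universal deformation ring of $\rb_1$. By local-global compatibility, $\Delta_m$ acts through the inertial characters of $\rho_1$ at the places above $Q_m$. Hence $R_m$ contains the image of $\Delta_m$.

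Let $h$ be the number of places of $F$ above $T$, and frame the deformation at these places. This adds $4h-1$ variables. By Lemma \ref{Lem:TW} and the Greenberg--Wiles formula, the framed ring is generated over the local lifting rings by $4n-4$ elements, compare \cite[Section 6.2]{ACC}. Indeed, each of the $2n$ places above $Q_m$ contributes $2$, and the complex place contributes $-4$. Modulo $\varpi$, each local lifting ring away from $\ell$ has dimension $4$ by \cite[Theorem 2.5]{Sho}. The two places above $\ell$ together contribute at most $10$, by Steps 1 and 2. So a power series ring in $4h-1$ variables over $R_m$ is a quotient of a fixed ring of dimension at most
\[
4(h-2)+10+(4n-4)=(4h-1)+(4n-1).
\]
It follows that the Hilbert--Samuel function of $R_m$ is $O(t^{4n-1})$, uniformly in $m$.

The dimension of $(Z_m\otimes_\Lambda k)/\mathfrak a$ is at most $r=\dim eN\otimes_\Lambda k$. Since $K_\ell$ is a pro-$\ell$ group, $k$ is a quotient of $W$. So $Z_m\otimes_\Lambda k$ is an $R_m$-module with at most $r$ generators, and its quotient by $\mathfrak a^t$ is killed by $\m_{R_m}^{rt}$. This proves (2).
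\end{proof}

A finitely generated $\Lambda_\infty$-module $Z$ is \emph{pseudo-null} if $\Ext^i_{\Lambda_\infty}(Z,\Lambda_\infty)=0$ for $i=0,1$. Such modules are torsion, and they form a Serre subcategory \cite{Ven}.

\begin{Prop}\label{Prop:PseudoNull}
There are $t_1,\dots,t_r\in I_\infty$ such that $N_\infty/\sum_it_iN_\infty$ is pseudo-null for both $\Sigma=S$ and $\Sigma=\emptyset$.
\end{Prop}
\begin{proof}
By the Noetherian property, we can choose the $t_i$ so that $\sum t_ieN_\infty=I_\infty eN_\infty$ for both values of $\Sigma$. The quotient $Z=eN_\infty/I_\infty eN_\infty$ is the patched module of the $Z_m$, so it satisfies both bounds of Lemma \ref{Lem:Bounds}.

By (2), $Z\otimes_\Lambda k$ is a torsion module over $k[[s_1,\dots,s_{4n}]]$. After a change of variables, Weierstrass preparation and Nakayama's lemma show that $Z$ is finitely generated over $\Lambda'=\Lambda[[s_1,\dots,s_{4n-1}]]$.

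Suppose that there is a nonzero $\Lambda'$-linear map $Z\to\Lambda'$. By Lemma \ref{Lem:Capture}, the induced map $Z\otimes_\Lambda W\to W[[s_1,\dots,s_{4n-1}]]$ is nonzero for some $W$. Its target is $\OO$-flat, which contradicts (1). So $\Hom_{\Lambda'}(Z,\Lambda')=0$. Since $Z$ is finitely generated over $\Lambda'$, we have $\Ext^{i}_{\Lambda_\infty}(Z,\Lambda_\infty)\simeq\Ext^{i-1}_{\Lambda'}(Z,\Lambda')$. Hence $Z$ is pseudo-null.

By Lemma \ref{Lem:Patched}, $N_\infty$ embeds in $L=(eN_\infty)^{\oplus s}$, compatibly with the $t_i$. The ideal $\mathfrak t=(t_1,\dots,t_r)$ of the Noetherian ring $\Lambda_\infty[t_1,\dots,t_r]$ has central generators, so the Artin--Rees lemma gives $N_\infty\cap\mathfrak t^jL\subset\mathfrak tN_\infty$ for some $j$. Thus $N_\infty/\mathfrak tN_\infty$ is a subquotient of the pseudo-null module $L/\mathfrak t^jL$.
\end{proof}

\subsection{The proof of Theorem \ref{Thm:Shimura}}\label{Sub:Hartogs} We construct an isomorphism $\theta:N_{S,\infty}\to N_{\emptyset,\infty}$ of $\Lambda_\infty$-modules such that
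\begin{equation}\label{Eq:Theta}
ey\,\theta=\varphi\,ey\qquad\text{for all }y\in\Gamma_F .
\end{equation}
Let $t\in I_m$. By Lemma \ref{Lem:Morita} we can write $t=\sum_jx_jex_j'$ with $x_j,x_j'\in\mathcal E$. Put $\theta_t=\sum_jx_j\varphi_mex_j'$. Each $eyx_je$ is a scalar in $\T_m$, the same on both sides, and so it commutes with $\varphi_m$. Therefore $ey\,\theta_t=\varphi_m\,eyt$. Patching these maps gives $\theta_i:N_{S,\infty}\to N_{\emptyset,\infty}$ with $ey\,\theta_i=\varphi\,eyt_i$.

Define $\theta$ on $\mathfrak tN_{S,\infty}$ by
\[
\theta\Bigl(\sum_it_in_i\Bigr)=\sum_i\theta_i(n_i).
\]
This is well defined, because the maps $ey$ are jointly injective on $N_{\emptyset,\infty}$. It satisfies \eqref{Eq:Theta}. By Lemma \ref{Lem:Patched} and Proposition \ref{Prop:PseudoNull},
\[
\Ext^1_{\Lambda_\infty}(N_{S,\infty}/\mathfrak tN_{S,\infty},\,N_{\emptyset,\infty})=0 .
\]
So $\theta$ extends to $N_{S,\infty}$. The extension still satisfies \eqref{Eq:Theta}, since the target is torsion free. The same construction applied to $\varphi^{-1}$ gives a map in the other direction. The two maps are mutually inverse by \eqref{Eq:Theta} and joint injectivity.

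Reducing modulo $\mathfrak a$ gives an isomorphism $\theta:N_S\to N_\emptyset$ that satisfies \eqref{Eq:Theta}. The maps $ey$ are jointly injective on $N_\emptyset$. Hence $\theta$ commutes with $\Gamma_F$, and with every operator that commutes with $\Gamma_F$ and $\varphi$. Modulo $\mathfrak a$, the map $\varphi$ is a limit of maps that commute with $G(\Q_\ell)$ and $\mathbf T'$, so it commutes with them too. Taking duals proves the theorem. \qed

\section{The proof of Theorem \ref{Thm:Main}}\label{Sec:Proof}

\subsection{Jacquet modules of the boundary} We keep the notation of Lemma \ref{Lem:Boundary}, with $T^+=T$.

\begin{Lem}\label{Lem:Jacquet}
For $v\in T'$, the natural map $J_v\Ind_{P(\Q_v)}^{G(\Q_v)}\sigma_1\to(\sigma_1\otimes\chi_M^{-1})^{U'_v}$ is an isomorphism.
\end{Lem}
\begin{proof}
Let $z=(u_v,1)$, a central element of $M(\Q_v)$. It generates a pro-$v$ group, so by the choice of $u_v$ it acts on $\sigma_1$ by the scalar $\chi_M(z)$. The Jacquet module has a filtration indexed by Bruhat cells $PwP$, and the closed cell gives $\sigma_1$. Suppose that the piece indexed by $w$ contains a nonzero vector on which $U'_v$ acts by $\chi_M$. All Weyl conjugates of $z$ lie in $U'_v$, so $z$ acts on a nonzero subquotient of $\sigma_1$ by $\chi_M(w^{-1}zw)$. For the cells other than the closed one, this value is $1$ or $\chi_M(z)^{-1}$. Both differ from $\chi_M(z)$ by Section \ref{Sub:chi}.
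\end{proof}

\subsection{Conclusion} The image of $\mathbf T$ in the endomorphisms of $H_1(Y'(U),V)\oplus H_1(Y(U),V)$ is a finite $\OO$-algebra. We choose $T$ so large that the operators at the primes in $T\setminus T_0$ generate it.

Apply $\Ext^2_\Lambda(-,\Lambda)$ to the isomorphism $N_S\simeq N_\emptyset$ of Theorem \ref{Thm:Shimura}, and take duals. By Proposition \ref{Prop:Reflexive}, Lemma \ref{Lem:Boundary} and the self-duality of $J$, we obtain an isomorphism
\[
J\Ind_P^G(\sigma_{1,S}\oplus\sigma_{2,S})\simeq J\Ind_P^G(\sigma_{1,\emptyset}\oplus\sigma_{2,\emptyset}),
\]
equivariant for $G(\Q_\ell)$ and $\mathbf T'$.

The functor of ordinary parts undoes parabolic induction at $\ell$, see \cite[Proposition 4.3.4]{Eme}. After we apply it, the centre of $M(\Q_\ell)$ separates $\sigma_1$ from $\sigma_2$, by Section \ref{Sub:chi}. Lemma \ref{Lem:Jacquet} then gives
\[
(\sigma_{1,S}\otimes\chi_M^{-1})^{U'}\simeq(\sigma_{1,\emptyset}\otimes\chi_M^{-1})^{U'},\qquad U'=\prod_{v\in T'}U'_v,
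\]
equivariantly for $M(\Q_\ell)$ and $\mathbf T'$.

The character $\chi_M$ is a locally constant function on $Y_M$. Multiplication by it identifies $\sigma_1\otimes\chi_M^{-1}$ with a sum of localizations of $\Ht^1(Y_M)$. These include the localization at $\m$, and $\Ht^0$ vanishes at all of them. Now take invariants under the subgroup $\prod_{v\in T}\Z_v^\times$ of the factor $\Gm$ and under the groups $U_v$ for $v\in T'\setminus S$, and apply $\Hom_{U_\ell}(V,-)$. By the Hochschild--Serre spectral sequence, the result is dual to an isomorphism between sums of localizations of $H_1(Y'(U),V)$ and of $H_1(Y(U),V)$, including the localizations at $\m$.

This isomorphism commutes with the Hecke operators at $T\setminus T_0$, because they act through $\mathbf T'$. By the choice of $T$, it commutes with all of $\mathbf T$. Localizing at $\m$ proves Theorem \ref{Thm:Main}. \qed

\end{document}
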